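# Exponential growth of homology torsion in regular towers of hyperbolic 3-manifolds and Bianchi groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every orientable finite-volume hyperbolic 3-manifold has a cofinal tower of regular finite covers $M_k$ with $\log|\operatorname{Tor}H_1(M_k;\mathbb Z)|/\operatorname{vol}M_k\to 1/6\pi$. This proves the strong form of Lê's conjecture for hyperbolic manifolds. The same holds for all Bianchi groups other than $\mathrm{PSL}_2(\mathcal O_{-3})$, and virtually for that group.

## 1. Introduction

Rahm and Fuchs [RF] computed the integral homology of several Bianchi groups. Above the virtual cohomological dimension, this homology is governed by finite subgroups [Ra]. The hard part is the torsion in $H_1$ of these groups and of their finite-index subgroups.

Write $t(N)=|\operatorname{Tor}H_1(N;\mathbb Z)|$ and $M_N=\mathbb H^3/N$. Bergeron–Venkatesh [BV], Lück and Lê predicted, in various forms, that $\log t(N)\sim\operatorname{vol}(M_N)/6\pi$. Lê's form [Lê2, Conjecture 1(a)] asks that this rate be attained along some sequence of normal subgroups converging to the trivial group. See also [FH, Conjecture 1.1].

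The best previous results are these.

* Lê [Lê2, Theorem 1] proved $\limsup\log t(N_k)/\operatorname{vol}M_{N_k}\le 1/6\pi$ for every nested sequence of finite-index normal subgroups with trivial intersection.
* Bergeron and Venkatesh [BV] proved exponential growth for strongly acyclic coefficients. These exclude $\mathbb Z$.
* In abelian towers, which are not cofinal, the growth is described by Mahler measures (Silver–Williams, Raimbault, Lê; see [Lê1]).
* Liu [Li1] found exhausting towers of uniform lattices with exponential growth. They are not normal in general.
* Guo [Guo] found cofinal towers with no torsion at all, which are not required to be regular over the base. Kammeyer [Ka] disproved the general determinant approximation conjecture, which had been the proposed route to lower bounds.

Lê points out that no hyperbolic 3-manifold was known to have a positive growth rate along any Benjamini–Schramm convergent sequence of covers, regular or not. I know of no later example. We obtain the exact rate, with regular covers.

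**Theorem 1.** *Let $\Gamma<\mathrm{PSL}_2(\mathbb C)$ be a lattice whose cusp stabilizers, if any, are $\mathbb Z^2$ or $\mathbb Z^2\rtimes\{\pm1\}$. There is a chain $N_1\supset N_2\supset\cdots$ of torsion-free finite-index normal subgroups of $\Gamma$, eventually contained in every finite-index subgroup, such that*
$$\lim_{k\to\infty}\frac{\log t(N_k)}{\operatorname{vol}M_{N_k}}=\frac1{6\pi}.$$

The hypothesis holds for all cocompact lattices and all torsion-free lattices. It also holds for $\Gamma=\mathrm{PSL}_2(\mathcal O_K)$ whenever $K\ne\mathbb Q(\sqrt{-3})$ is imaginary quadratic. Humbert's volume formula then gives
$$\frac{\log t(N_k)}{[\Gamma:N_k]}\longrightarrow\frac{|d_K|^{3/2}\,\zeta_K(2)}{24\pi^3}.$$
We make no claim about congruence towers, or about all normal towers.

The proof also gives the following.

**Theorem 2.** *Let $\varphi$ be an orientation-preserving pseudo-Anosov map of a closed surface $\Sigma$, with mapping torus $M$. Let $\varphi'$ range over lifts of powers $\varphi^k$ to finite covers $\Sigma'$, and let $\rho(\varphi')$ be the spectral radius on $H_1(\Sigma')$. Then*
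$$\sup\frac{\log\rho(\varphi')}{k}\ \ge\ \frac{\operatorname{vol}M}{3\pi|\chi(\Sigma)|}.$$

Liu [Li2] proved that this supremum is positive, as McMullen had conjectured. Kojima and McShane [KMc] proved the same lower bound for the topological entropy, which dominates the left side.

**Outline.** A Markov partition expresses $e^{\operatorname{vol}/6\pi}$ as a Fuglede–Kadison determinant attached to a directed graph. Such determinants are only upper semicontinuous under finite approximation, because of small singular values. We build a cover in which all but finitely many cycles either pass through certain isolated arcs or can be removed by Jensen's inequality (§§4–6). In suitable regular covers, the lifts of these arcs carry independent phases (§7). Gurvits's inequality then bounds a Mahler measure below by a quantity that involves only large singular values, and is lower semicontinuous (§8). Abelian covers turn the Mahler measure into torsion (§9).

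Combining Markov partitions with separability follows Liu [Li2]. The use of capacity to find large minors is in the spirit of [Gur, AO].

## 2. Results used

**(A) Covers** [Ag, BW, HW, KM]; see also [AFW]. A closed hyperbolic 3-manifold has a finite cover that fibers, has $b_1\ge2$, and has the fundamental group of a compact special cube complex with quasi-Fuchsian hyperplane groups. This group is a virtual retract of a right-angled Artin group, and its cyclic subgroups are virtual retracts. Every finitely generated subgroup is separable, and is either quasiconvex or a virtual fiber group. Products of finitely many quasiconvex subgroups are separable [Mi]. An infinite set of cosets of a quasiconvex subgroup contains pairs arbitrarily far apart [HrW].

**(B) Determinants.** Let $G=F\rtimes\langle t\rangle$, with $F$ a surface group. Let $\mathcal U(G)$ be the algebra of operators affiliated with its von Neumann algebra. For matrices over $\mathcal U(G)$, let $\Delta$ be the Fuglede–Kadison determinant and put
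$$\mathcal L(A)=\operatorname{Tr}\log^+|A|.$$
On matrices with $\mathcal L<\infty$, the determinant is multiplicative, and it is the product over the diagonal blocks of a block triangular matrix [HS]. Moreover [FK],
$$\mathcal L(AB)\le\mathcal L(A)+\mathcal L(B),\qquad \log\Delta(1-A)\le\mathcal L(A)+r\log2\quad(A\text{ of size }r\times r).$$

The division closure $\mathbb K_F$ of $\mathbb QF$ is a skew field [Lin]. The Ore field $\mathbb K=\mathbb K_F(t)$ is the division closure of $\mathbb QG$ in $\mathcal U(G)$. It also lies in the skew Laurent series field $\hat{\mathbb K}=\mathbb K_F((t))$. The quantity $\mathcal L$ is finite over $\mathbb K$, because injective square matrices over $\mathbb QG$ have positive determinant [Lü, Chapters 10 and 13].

We need one remark. Suppose $B$ is a matrix of absolutely summable series in $G$ that are Laurent in $t$, and $y$ is a vector over $\mathbb K$. If $yB=0$ over $\hat{\mathbb K}$, then $yB=0$ in $\mathcal U(G)$. To see this, multiply $y$ on the left by an injective operator so that it becomes a Laurent polynomial in $t$ with bounded coefficients, and compare coefficients. The same applies to $By=0$.

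**(C) Gurvits** [Gur]. Let $A_1,\dots,A_m$ be positive semidefinite $m\times m$ matrices, and let $q(y)=\det\sum y_iA_i$. The coefficient of $y_1\cdots y_m$ in $q$ is at least $\frac{m!}{m^m}\inf_{y>0}q(y)/(y_1\cdots y_m)$.

**(D) Habegger** [Ha]. For a Laurent polynomial $f$, there are a constant $c$ and infinitely many primes $p$ such that every nonzero value of $f$ at a tuple of $p$-th roots of unity has modulus at least $p^{-c}$.

Until §9, $\Gamma$ is any group containing the fundamental group of a closed orientable hyperbolic 3-manifold as a finite-index normal subgroup. It acts on $\mathbb H^3$ by Mostow rigidity. We fix a finite-index subgroup $G$ as in (A), and put $M=M_G$.

## 3. The Markov graph

Let $\varphi:\Sigma\to\Sigma$ be the monodromy of $M$, let $\mu>1$ be its dilatation, and let $\psi:G\to\mathbb Z$ be the fibered class. Choose a Markov partition whose stable and unstable boundaries $\partial^s,\partial^u$ consist of initial segments of separatrices [FLP].

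A *rectangle of height $h$* is the image under $\tilde\varphi^{-h}$ of a lifted rectangle in $\tilde\Sigma$. These are the vertices of a directed graph $\mathcal D$. There is an arrow from a rectangle of height $h$ to one of height $h+1$ if their interiors meet. The group $G$ acts freely on $\mathcal D$, shifting heights by $\psi$. Embed $\mathcal D$ equivariantly in $\mathbb H^3$. We use three facts.

* Directed paths are uniform quasigeodesics, since height is coarsely Lipschitz.
* For every finite-index $G'\le G$, the graph $\mathcal D/G'$ is strongly connected, since the lifted suspension flow is transitive.
* There is at most one directed path between two vertices. Indeed, the interiors of the two rectangles have convex intersection in the singular flat metric, and this intersection misses all rectangle boundaries of intermediate heights.

Choose a lift of each vertex of $\mathcal D/G$, and an orientation of its unstable direction. Each arrow then has a label $\pm g$ with $g\in G$, where the sign compares the orientations. Let $J$ be the labelled adjacency matrix. Rows index starting points, and labels multiply from left to right. The label of a path of length $l$ has $\psi$-value $l+O(1)$.

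For $N\le G$ of finite index and a character $\chi$ of $N$, let $J_\chi$ be the twisted adjacency matrix of $\mathcal D/N$. Define
$$f_N(\chi)=\det(1-J_\chi),\qquad \mathfrak m(f_N)=\int\log|f_N(\chi)|\,d\chi,$$
where the integral is over unitary characters of $H_1(N)/\mathrm{torsion}$.

**Lemma 3.1.** *(a) $\log\Delta(1-J)=\operatorname{vol}(M)/6\pi$.*

*(b) For each $N$ there is a finite set $E\subset N\setminus\ker\psi$ with the following property. If $\chi$ takes values in a commutative ring $O$, and $1\pm\chi(g)$ are units for all $g\in E$, then $H_1(M_N;O_\chi)=\operatorname{coker}(1-J_\chi)$.*

*Proof.* We use the train track of the partition (compare [BH]). The surface $\Sigma\setminus\partial^u$ retracts to a graph with one real edge per rectangle, and one infinitesimal edge per arc along which two stable sides are glued. Adding a disc for each singular point gives a cell structure on $\Sigma$.

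Since $\varphi$ maps $\Sigma\setminus\partial^u$ into itself, it is homotopic to a cellular map that sends vertices to vertices, infinitesimal edges to infinitesimal edges, and discs to discs. On real edges modulo infinitesimal ones, it acts by $J$.

So the chain complex of the mapping torus has a based filtration with two-term quotients. One differential is $1-J$, from degree 2 to degree 1. The others have the form $1-K$, with $K$ zero or a cyclic monomial matrix whose cycle has $\psi\ne0$. This gives (b).

These other quotients have Fuglede–Kadison determinant 1. Thus (a) is the Lück–Schick formula for $L^2$-torsion [Lü, Theorem 4.3]. ∎

Suppose two directed paths stay within distance $D$ over the heights $[h_0,h_1]$, and let $y,y'\in\tilde\Sigma$ have these itineraries. Then $\tilde\varphi^hy$ and $\tilde\varphi^hy'$ are at distance
$$O_D(\mu^{h_0-h})\text{ in the stable direction},\qquad O_D(\mu^{h-h_1})\text{ in the unstable direction}.\tag{1}$$

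Only finitely many periodic points lie on $\partial^s\cup\partial^u$. A *corner line* is the itinerary of a quadrant at a lift of such a point. Corner lines are periodic and form finitely many $G$-orbits.

**Lemma 3.2.** *If the two paths above agree at height $h_1$ and differ at height $h_1-1$, then each follows a corner line over $[h_0+k,h_1-k]$, where $k=k(D)$.*

*Proof.* Choose $y,y'$ on one stable segment of the last rectangle. Between them is a point $y''$ on the unstable boundary at height $h_1-1$. At height $h$, the segment has length $O(\mu^{h_0-h})$, and $y''$ is within $O(\mu^{h-h_1})$ of a singular orbit. So over $[h_0+k,h_1-k]$, each of $y,y'$ stays in a small quadrant along that orbit. ∎

## 4. Walls and generic lines

A *wall* is a component of the preimage in $\mathbb H^3$ of a closed embedded co-oriented surface in a finite cover, whose stabilizer is quasiconvex of infinite index. It separates $\mathbb H^3$ into two sides. It is *positive* if $\mathcal D$ crosses it transversally, always in the positive direction. A directed path crosses a positive wall at most once, and does so exactly when the wall separates its ends.

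By Fried's theorem [Fr; FLP, Exposé 14], the open fibered cone containing $\psi$ consists of the classes that are positive on all directed cycles of $\mathcal D/G$. Classes on its boundary are not fibered [Th].

**Lemma 4.1.** *A primitive class $x$ on the boundary of this cone is dual to a connected surface $S$ whose lifts are positive walls. The complementary regions of these walls also have quasiconvex stabilizers of infinite index.*

*Proof.* Since $x\ge0$ on directed cycles, it is represented on $\mathcal D/G$ by a nonnegative integer cocycle. Use this cocycle to map the graph to the circle, monotonically on arrows. Extend the map to $M$ and take a regular preimage.

Whenever two components both point into, or both point out of, one complementary region, tube them together away from the graph. This process ends with a connected surface, because $x$ is primitive.

All the stabilizers are finitely generated subgroups of $\ker x$. None is a virtual fiber group, since $x$ is not fibered. ∎

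As $b_1\ge2$, the class $\psi$ is a positive combination of two such classes. This gives a $G$-invariant family $\mathcal P$ of positive walls such that every sufficiently long directed path crosses one of them.

Call a $G$-invariant family $\mathcal O$ of closed connected subsets of $\mathbb H^3$ *admissible* if it has finitely many orbits, and each member is cocompact under its stabilizer, which is quasiconvex of infinite index. A periodic directed line $\gamma\subset\mathcal D$ is *generic* for $\mathcal O$ if no nontrivial element of its stabilizer preserves a member of $\mathcal O$ or a corner line. We parametrize $\gamma$ by height and use nearest-point projection to $\gamma$.

**Lemma 4.2.** *Generic lines exist. For a generic line $\gamma$ there is $R_0$ such that:*

*(a) each member of $\mathcal O$ has projection to $\gamma$ of diameter at most $R_0$;*

*(b) a directed path with points projecting to heights $h<h'$ contains $\gamma[h+R_0,h'-R_0]$;*

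*(c) $\gamma$ shares no segment of length $R_0$ with a corner line or with a different translate of $\gamma$.*

*Proof.* Add the corner lines to $\mathcal O$. If a nontrivial element preserves both a directed line and $U\in\mathcal O$, then the line lies within a uniform distance $D$ of $U$.

The part of $\mathcal D$ within distance $D$ of $U$, modulo the stabilizer of $U$, is a finite graph. By separability it embeds as a proper subgraph of some strongly connected $\mathcal D/G'$. So from each of its vertices, some directed path leaves it. Treating the finitely many vertices of these graphs one after another, we obtain a directed path in $\mathcal D/G$ that lifts to none of them. Any directed cycle containing this path gives a generic line.

If (a) failed, arbitrarily long segments of $\gamma$ would lie uniformly close to members of $\mathcal O$. Local finiteness would then give a nontrivial element preserving both $\gamma$ and a member.

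In (b), hyperbolicity shows that the path fellow-travels $\gamma$ over the given heights, up to bounded ends. The periodic point of $\gamma$ lies in the interiors of its rectangles, so (1) forces the itineraries to agree.

Part (c) follows from periodicity. ∎

**Lemma 4.3.** *Let $\gamma$ be generic for $\mathcal P$. There is $R$ with the following property. Suppose that any two walls of $\mathcal P$ that are crossed by a directed path $p$, and lie within distance $R$ of each other, are crossed by a common translate of $\gamma$. Then $p$, without its first and last $R$ steps, lies on a translate of $\gamma$.*

*Proof.* By compactness and Lemma 4.2(c), it suffices to treat a bi-infinite path $p$ satisfying the hypothesis for all pairs of walls.

By (A), $p$ crosses walls that are arbitrarily far apart. By Lemma 4.2(a,b), it therefore contains a very long segment of a translate of $\gamma$, say of $\gamma$ itself.

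Suppose $p$ leaves $\gamma$ at height $h$. Choose a wall $U\in\mathcal P$ crossing the segment long before $h$, and let $V$ be any wall of $\mathcal P$ crossed after $h$. By (a) and (b), $V$ projects above $h-O(1)$. A translate of $\gamma$ crossing both $U$ and $V$ thus shares a long segment with $\gamma$, so it equals $\gamma$.

Hence all the infinitely many walls $V$ cross $\gamma$, and their projections are unbounded above. By (b), $p$ contains the forward ray of $\gamma$, a contradiction. The backward direction is symmetric. ∎

Given $R$, a *chain* is a sequence of at most four members of $\mathcal O$, with consecutive members within distance $R$.

**Lemma 4.4.** *Let $H\le G$ be quasiconvex and let $\mathcal K\subset\mathcal O$ be finite. There is a finite-index subgroup $G'\supset H$ such that, for $U,V\in\mathcal K$ and $g\in G'$:*

*(a) if $U=gV$, then $U\in HV$;*

*(b) if $d(U,gV)\le R$, then $(U,gV)$ is a $G$-translate of $(U,hV)$ for some $h\in H$;*

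*(c) if a chain joins $U$ to $gV$, then a chain joins $U$ to $hV$ for some $h\in H$.*

*Proof.* The set of $g\in G$ satisfying any one of these hypotheses is a finite union of products $\Pi$ of cosets of stabilizers. In (b), each $\Pi$ is a double coset and corresponds to one orbit of pairs.

If $\Pi\cap H=\emptyset$, then $H\Pi$ is separable and does not contain $1$. Choose a finite-index normal subgroup $N$ missing all these sets $H\Pi$, and put $G'=HN$. ∎

**Proposition 4.5.** *After replacing $M$ by a finite cover, there is a primitive boundary class $x$ such that the directed cycles with $x=0$ are the powers of finitely many disjoint simple cycles.*

*Proof.* Take $\gamma_0$ generic for $\mathcal P$, with stabilizer $H$. Let $\mathcal K$ represent the $H$-orbits of walls of $\mathcal P$ crossing $\gamma_0$. Take $R$ from Lemma 4.3 and $G'$ from Lemma 4.4.

Let $x\in H^1(G';\mathbb Z)$ count crossings with the walls in $\mathcal P\setminus G'\mathcal K$. It is nonnegative on directed cycles and vanishes on $\gamma_0$.

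If $x$ vanishes on a directed cycle, then the lift of that cycle is a $G$-translate of $\gamma_0$, by Lemmas 4.4(b) and 4.3. So there are finitely many such primitive cycles. They are simple and disjoint, since otherwise they would generate infinitely many. In particular $x\ne0$, and $x$ lies on the boundary of the cone. Divide it to make it primitive. ∎

From now on $M=M_G$ denotes this cover, and $S$ is the surface of Lemma 4.1 dual to $x$. We call its lifts *$x$-walls* and add them to $\mathcal P$. The closures of their complementary regions are *slabs*. The slabs and $x$-walls are the vertices and edges of a directed tree.

## 5. The transfer matrix

Fix a rational $\lambda\in(0,1)$, and give an arrow labelled $\pm g$ the *weight* $\pm\lambda g$. We subdivide arrows at distinguished points when convenient, which changes no determinant.

Put $v_\lambda=\log\Delta(1-\lambda J)$. The automorphisms $g\mapsto z^{\psi(g)}g$, $|z|=1$, show that the Brown measure $\beta$ of $J$ is rotation invariant. Hence $v_\lambda=\int\log^+|\lambda z|\,d\beta(z)$, and
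$$v_\lambda\longrightarrow\operatorname{vol}(M)/6\pi\quad\text{as }\lambda\uparrow1.\tag{2}$$
We assume $v_\lambda>0$.

The *ports* are the $r$ points of $S\cap\mathcal D/G$. Let $T$ be the $r\times r$ matrix of total weights of directed paths between ports that meet no port in between.

By Proposition 4.5, the number of such paths of length $l$ is polynomially bounded in $l$. So $T$ is absolutely summable. It is also a matrix over $\mathbb K$, since $1-T$ is a Schur complement of $1-\lambda J$. The complementary block has determinant 1, because its only cycles are disjoint and simple.

Thus $\log\Delta(1-T)=v_\lambda$. Now factor $1-T^w=\prod_{\zeta^w=1}(1-\zeta T)$ and use the automorphisms $g\mapsto\zeta^{x(g)}g$. This gives
$$\log\Delta(1-T^w)=wv_\lambda.\tag{3}$$

For an $x$-wall $W$ and a point $u\in\mathcal D$, define a column $c(W,u)\in\hat{\mathbb K}^r$. Its entry at a port is the total weight of the directed paths to $u$ from the points of $W$ over that port.

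Call $u$ a *gate* for $W$ if every directed path from $W$ to a point in the future of $u$ passes through $u$. In that case, for $u'$ in the future of $u$,
$$c(W,u')=c(W,u)\cdot(\text{weight of the path from }u\text{ to }u').\tag{4}$$

**Lemma 5.1.** *There are constants $d,k$ such that, if $u$ is not a gate for $W$, then every directed path from $W$ to $u$ follows a corner line from its $d$-th crossing of an $x$-wall until $k$ steps before $u$.*

*Proof.* Some path $p'$ from $W$ to a point $u'$ in the future of $u$ misses $u$. Extend the given path to $u'$, and call the result $p$. By uniqueness of directed paths, $p$ and $p'$ first meet after $u$.

Since $W$ is quasiconvex, the two paths fellow-travel wherever $p$ is far from $W$. This holds after boundedly many crossings. Now apply Lemma 3.2. ∎

Let $\mathcal R\subset\hat{\mathbb K}^r$ be the right span of the columns $c(W,u)$ for which $u$ is a gate for $W$. As a subspace, it is closed in the $t$-adic topology.

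We have $T\mathcal R\subset\mathcal R$. Indeed, $Tc(W,u)=\sum c(W',u)$ over the $x$-walls $W'$ immediately preceding $W$. If $c(W,u)\ne0$ and $u$ is a gate for $W$, then it is a gate for each such $W'$.

Reversing time defines reverse gates and a space of rows $\mathcal R'$ with $\mathcal R'T\subset\mathcal R'$.

**Proposition 5.2.** *Let $P,P'$ be matrices over $\mathbb K$ such that the columns of $P$ span $\mathcal R$ and the rows of $P'$ span $\mathcal R'$. Then*
$$\mathcal L(P'T^wP)\ge wv_\lambda-O(1)\qquad(w\to\infty).$$

*Proof.* Each column of $T^w$ is a sum of columns $c(W,u)$. Let $B_w$ be the part of $T^w$ coming from non-gates.

By Lemma 5.1, each path contributing to $B_w$ consists of a path with $d$ crossings followed by one of boundedly many tails. So the $\ell^1$-norm of $B_w$ is bounded independently of $w$.

The columns of $T^w-B_w$ lie in $\mathcal R$. Thus $yT^w=yB_w$ for every row $y$ over $\mathbb K$ with $yP=0$. Symmetrically, $T^wz=B'_wz$ whenever $P'z=0$, with $B'_w$ uniformly bounded. By (B), these identities hold in $\mathcal U(G)$.

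The subspaces $I=\operatorname{im}P$ and $K=\ker P'$ of $\mathbb K^r$ are $T$-invariant. In a basis adapted to $0\subset I\cap K\subset I\subset\mathbb K^r$, the matrix $T^w$ is block triangular. Its three diagonal blocks are obtained from
$$B'_w,\qquad P'T^wP,\qquad B_w$$
by multiplying on both sides by fixed matrices over $\mathbb K$. Now apply (B) and (3). ∎

In particular, $\mathcal R$ and $\mathcal R'$ are nonzero.

## 6. A cover with isolated arcs

The embedding in (A) is induced by a map to a Salvetti complex. Transverse preimages of its hyperplanes give walls, and the embedding is obtained by reading the crossings with them. Let $\mathcal W$ consist of all $\Gamma$-translates of these walls and of the walls in $\mathcal P$.

Let $\mathcal O$ consist of $\mathcal W$ and the slabs. Fix $\gamma$ generic for $\mathcal O$, and take $R$ from Lemma 4.3. The line $\gamma$ lies in no slab, so it crosses $x$-walls periodically. Fix an even integer $a$ that is large compared with the constants of Lemmas 4.2, 4.3 and 5.1.

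### Routes

Fix an $x$-wall $W$, with stabilizer $C$. Choose gates $u_i$ for $W$ whose columns form a basis of $\mathcal R$. Choose reverse gates $u'_j$ for $W$ whose rows form a basis of $\mathcal R'$.

For each pair $\alpha=(i,j)$, choose a forward ray from $W$ through $u_i$, and a backward ray from $W$ through $u'_j$, each eventually following a translate of $\gamma$. Their endpoints lie in the domain of discontinuity of $C$.

We may put all these endpoints in distinct $C$-orbits. Indeed, a late detour onto another translate of $\gamma$ moves an endpoint by an arbitrarily small nonzero amount.

Let $A_\alpha$ be the positive side of a late $x$-wall on the forward ray. Let $B_\alpha$ be the negative side of an early $x$-wall on the backward ray. By north–south dynamics, these half-spaces shrink to the endpoints as the walls recede. We can therefore make all their $C$-translates disjoint from one another and from $W$.

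Let $\gamma_\alpha$ be the line followed by the forward ray. Choose $g_\alpha\in G$ carrying the line followed by the backward ray onto $\gamma_\alpha$, shifted so far that $\gamma_\alpha$ crosses consecutive $x$-walls
$$W_0=\partial A_\alpha,\ W_1,\ \dots,\ W_l=g_\alpha\partial B_\alpha,\qquad l\ge10a.$$
We suppress $\alpha$ in this notation. *Route $\alpha$* follows the forward ray from $W$, then $\gamma_\alpha$, and then the $g_\alpha$-translate of the backward ray up to $g_\alpha W$. Its *corridor* is the region between $W_0$ and $W_l$. Let $z_\alpha$ be the point where it crosses $W_{5a}$.

By Klein combination, $H=\langle C,(g_\alpha)_\alpha\rangle$ is the free product of $C$ and the free group on the $g_\alpha$. It is not a closed surface group, so it is quasiconvex. The $H$-translates of the corridors are disjoint. The only $H$-translate of a route that enters the corridor of $\alpha$ is route $\alpha$ itself.

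The $H$-translates of the routes trace out a subtree $\mathcal T$ of the tree of slabs. In $\mathcal T$, a directed path from the edge $W$ runs through one corridor and then reaches an edge of $HW$. Going backward from the corridor of $\alpha$ leads uniquely to $W$.

By Lemma 4.2(a) and the choice of $a$, we have the following.

> $(*)$ Let $2a\le i\le8a$. A chain starting at $W_i$, or at the slab between $W_i$ and $W_{i+1}$, lies strictly between $W_{i-a/2}$ and $W_{i+a/2}$. If it ends at $hV$, where $h\in H$ and $V$ is met by a route, then $h=1$ and that route is $\alpha$.

### The cover

Let $\Lambda$ be large. Let $\mathcal K$ consist of the slabs and the walls of $\mathcal P$ met by routes, together with the $x$-walls within distance $\Lambda$ of some $z_\alpha$. Let $G_1\supset H$ be given by Lemma 4.4, and put $M_1=M_{G_1}$.

The image $S_1$ of $W$ in $M_1$ is a degree-one lift of $S$. Let $Y_3^\alpha,\dots,Y_7^\alpha$ be the images of $W_{3a},W_{4a},\dots,W_{7a}$.

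Call a wall of $\mathcal P$ *blocked* if it is disjoint from $G_1W$ and is not $G_1$-equivalent to a wall crossed by a route. A *traversal* is a directed path in $M_1$ from $S_1$ to $S_1$ that meets neither $S_1$ nor a blocked wall in between.

By Lemma 4.4(a), $\mathcal T/H$ embeds in the graph of slabs of $M_1$. All $x$-walls outside this subgraph are blocked. So every traversal runs through exactly one corridor. Its part from $Y_3^\alpha$ to $Y_7^\alpha$, extended slightly at both ends, is an *$\alpha$-tube*.

**Lemma 6.1.** *In $M_1$ the following hold.*

*(a) The tubes are finitely many disjoint arcs. Each lifts into a translate of $\gamma$.*

*(b) No sequence of at most four successively intersecting images of walls of $\mathcal W$ joins two of the surfaces $Y_3^\alpha,\dots,Y_7^\alpha,S_1$.*

*(c) An image of a wall of $\mathcal W$ that meets $Y_5^\alpha$ meets traversals only in $\alpha$-tubes, strictly between $Y_4^\alpha$ and $Y_6^\alpha$.*

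*Proof.* For (b) and (c), lift the configuration to a chain, and apply Lemma 4.4(c) and $(*)$. In (c), the last member of the chain is a slab containing the given point of the traversal.

For (a), let $p$ be a lift of the part of a traversal between the wall indices $2a$ and $8a$. Let $U\in\mathcal P$ be crossed by $p$. Up to $G_1$, the wall $U$ meets a corridor slab $V$ in this range.

By Lemma 4.4(c) and $(*)$, $U$ misses $G_1W$. Since $U$ is not blocked, it is $G_1$-equivalent to a wall $U_0$ crossed by a route. By Lemma 4.4(b) and $(*)$, $U_0$ lies within distance $R$ of $V$ and crosses $\gamma_\alpha$.

Let $U'$ be a second such wall, within distance $R$ of $U$. Then $(U,U')$ is a translate of $(U_0,hU_0')$ for some $h\in H$, and $(*)$ gives $h=1$. Thus Lemma 4.3 applies. The traversal follows a translate of $\gamma$ from index $5a/2$ to index $15a/2$.

If two lifted tubes meet, splice their traversals at a common point. The result is again a traversal. Its translate of $\gamma$ shares a long segment with each of the two original translates, so the tubes coincide. Finally, there are finitely many tubes because the graph meets $Y_5^\alpha$ in a finite set. ∎

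The *marked points* are the points where the $\alpha$-tubes cross $Y_5^\alpha$, for all $\alpha$. Let $\nu$ be their number. They include the images of the $z_\alpha$.

Let $P$ be the $r\times\nu$ matrix of total weights of initial segments of traversals, from ports to marked points. Let $P'$ be the $\nu\times r$ matrix defined by final segments. Like $T$, both are absolutely summable matrices over $\mathbb K$.

**Lemma 6.2.** *Suppose $\Lambda$ is large enough. For any choice of one pair $\alpha=(i,j)$ for each $i$, the columns of $P$ at the chosen $z_\alpha$ span $\mathcal R$. For any choice of one pair for each $j$, the corresponding rows of $P'$ span $\mathcal R'$.*

*Proof.* Let $W'\in G_1W$. The blocked walls and the other walls of $G_1W$ are disjoint from $W'$. So a directed path from $W'$ to $z_\alpha$ crosses one of them exactly when that wall separates $W'$ from $z_\alpha$. This condition does not depend on the path.

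Hence the column of $P$ at $z_\alpha$ is a sum of complete columns $c(W',z_\alpha)$. Every contributing path ends with a long segment of a translate of $\gamma$. By Lemmas 5.1 and 4.2(c), $z_\alpha$ is a gate for each contributing $W'$. So the column lies in $\mathcal R$.

The term $W'=W$ occurs. By (4), it is $c(W,u_i)$ times a fixed monomial. No other wall of $HW$ occurs, by the description of $\mathcal T$. All the remaining walls $W'$ are farther than $\Lambda$ from $z_\alpha$, by Lemma 4.4(a). Their contribution therefore tends to $0$ in the $t$-adic topology as $\Lambda\to\infty$.

Linear independence is an open condition, so the chosen columns form a basis of $\mathcal R$. The argument for rows is symmetric. ∎

Fix such a $\Lambda$. For $w\ge1$, cut $M_1$ along $S_1$ and insert $w$ consecutive copies of $M$ cut along $S$. This gives a cover $M^{(w)}=M_{G^{(w)}}$ of $M$ of degree $w+[G:G_1]$.

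The blocked surfaces are disjoint from $S_1$, so they persist in $M^{(w)}$. Let $X\subset\mathcal D/G^{(w)}$ be the union of the traversals and the inserted part of the graph. By Lemma 6.1(b), the insertion does not affect the walls that meet the $Y_l^\alpha$. So Lemma 6.1 remains valid in $M^{(w)}$, with $X$ in place of the traversals.

Delete the arrows crossing blocked surfaces. Every remaining directed cycle with $x>0$ contains a marked point. The matrix of total weights of paths between consecutive marked points is
$$Q=P'T^wP,\tag{5}$$
and all these paths lie in $X$. **The data $\nu$, $P$ and $P'$ do not depend on $w$.**

## 7. Regular covers with independent phases

**Proposition 7.1.** *Every finite-index subgroup of $G^{(w)}$ contains a finite-index subgroup $N$, normal in $\Gamma$, with the following property. In $M_N$, each component of the preimage of $Y_5^\alpha$ meets each component of the preimage of $X$ in at most one point.*

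*Proof.* By separability, choose a finite-index $N_1\lhd\Gamma$ inside the given subgroup such that all walls of $\mathcal W$ project to embedded surfaces in $M_{N_1}$. We also call these surfaces walls.

**Step 1: two walls determine a tube.** Let $A$ be the right-angled Artin group with one generator for each wall of $M_{N_1}$, where two generators commute if the walls meet. Reading crossings gives a homomorphism $\theta:N_1\to A$.

Let $V_m$ be the intersection of the kernels of all maps from $A$ to groups of order at most $m$. It has finite index and is preserved by every endomorphism of $A$. Put $N_2=\theta^{-1}(V_m)$. This subgroup is normal in $\Gamma$, because $\Gamma$ permutes the walls.

The embedding in (A), restricted to $N_1$, factors through $\theta$, and its image is a virtual retract. So $N_2$ lies in any prescribed finite-index subgroup once $m$ is large.

We claim that, for large $m$, a lifted tube in $M_{N_2}$ is determined by the two walls over $Y_3^\alpha,Y_4^\alpha$ that it crosses. The same argument applies to $Y_6^\alpha,Y_7^\alpha$.

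In $\mathbb H^3$, a tube $\tau$ is determined by its pair of walls $(U_3,U_4)$, by Lemma 4.2. Let $C_3,C_4$ be their stabilizers in $N_1$. The elements $n\in N_1$ for which $(U_3,nU_4)$ belongs to a tube $\tau'$ form finitely many double cosets $C_3nC_4$. For large $m$, the group $N_2$ misses all of them except $C_3C_4$. There are only finitely many $\tau$ to consider modulo $N_1$.

So if $n\in N_2$, then $n=c_3c_4$ with $c_l\in C_l$, and $\tau'=c_3\tau$. Each $\theta(c_l)$ is conjugate to a word in the walls meeting the image of $U_l$. These two sets of generators are disjoint, by Lemma 6.1(b).

Apply the retraction of $A$ onto the first set of generators to $\theta(c_3)\theta(c_4)\in V_m$. It kills $\theta(c_4)$ and sends $\theta(c_3)$ to a conjugate of itself. Hence $c_3\in N_2$, which proves the claim.

**Step 2: a free product.** Let $\sigma$ be a wall of $M_{N_2}$ over $Y_5^\alpha$. Consider three sets of walls of $M_{N_2}$:

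* those over $Y_3^\alpha\cup Y_4^\alpha$;
* those meeting $\sigma$;
* those over $Y_6^\alpha\cup Y_7^\alpha$.

By Lemma 6.1(b), no wall meets members of two of these sets. Let $E_-,E_0,E_+$ be the $\mathbb F_2$-vector spaces with these sets as bases. Reading crossings modulo 2 gives a homomorphism $\theta_\sigma$ from the fundamental groupoid of $M_{N_2}$ to $E_-*E_0*E_+$. (For endpoints lying on walls, count each wall as part of its negative side.)

On the preimage $X_2$ of $X$, this homomorphism is trivial outside the $\alpha$-tubes. By Lemma 6.1(c), a tube $\tau$ reads $\beta_-(\tau)\beta_0(\tau)\beta_+(\tau)$, with factors in $E_-,E_0,E_+$ respectively. By Step 1, the elements $\beta_-(\tau)$ are nontrivial and pairwise distinct, and so are the elements $\beta_+(\tau)$. We deduce:

> $(**)$ If $h$ is a path in $X_2$, not necessarily directed, between marked points on $\sigma$, and $\theta_\sigma(h)\in E_0$, then $h$ is closed and $\theta_\sigma(h)=1$.

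To see this, collapse the complement of the $\alpha$-tubes to a point, and reduce the image of $h$. If the reduced path is trivial, we are done.

Otherwise, kill $E_0$. Each passage through the collapsed point joins two different tube ends, so it reads a nontrivial word. Consecutive passages are joined by a tube, which has one end in $E_-$ and the other in $E_+$, so these words do not cancel. Thus $\theta_\sigma(h)\notin E_0$. This proves $(**)$.

For fixed endpoints, the values $\theta_\sigma(h)$ form either the empty set or a coset of a finitely generated subgroup. Such cosets are separable in the virtually free group $E_-*E_0*E_+$. Choose a finite quotient $q_\sigma$ that separates each of these cosets from all elements of $E_0$ outside it.

**Step 3: the subgroup $N$.** Let $N_3\le N_2$ be the kernel of the mod 2 intersection numbers with all walls of $M_{N_2}$. It is normal in $\Gamma$. Let $N$ be the normal core in $\Gamma$ of
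$$N_3\cap\bigcap_{\alpha,\sigma}\ker(q_\sigma\theta_\sigma).$$

Each wall meets at most one of the three sets in Step 2. So every $\theta_\sigma$ kills $\operatorname{Stab}_{N_3}(U)$, for every $U\in\mathcal W$. This family of stabilizers is $\Gamma$-invariant, so $N$ contains all of them.

Now let $z,z'$ be marked points in $M_N$. Suppose they are joined by a path $h$ over $X$, and also by a path $c$ in a wall over $Y_5^\alpha$. Project both paths to $M_{N_2}$, where $c$ lies in some $\sigma$.

Then $q_\sigma\theta_\sigma(h)=q_\sigma\theta_\sigma(c)$ and $\theta_\sigma(c)\in E_0$. By the choice of $q_\sigma$ and by $(**)$, the projection of $c$ is closed and $\theta_\sigma(c)=1$. So this loop has even intersection with every wall. It therefore belongs to a wall stabilizer in $N_3$, and hence to $N$. Thus $z=z'$. ∎

## 8. The Mahler measure

Fix $w$. Let $N$ run through a sequence of subgroups given by Proposition 7.1 that is eventually contained in every finite-index subgroup. Put $n=[G^{(w)}:N]$.

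**Proposition 8.1.** *We have $\liminf\mathfrak m(f_N)/n\ge wv_\lambda-O(1)$, where the constant is independent of $w$.*

*Proof.* After conjugation by a diagonal matrix of group elements, $Q$ is a matrix over $\ell^1(G^{(w)})$. Let $Q_\chi$ be its image in the representation induced from a unitary character $\chi$ of $N$. This is a $\nu n\times\nu n$ matrix, indexed by the marked points of $M_N$.

**Step 1: independent phases.** Haar measure on characters is invariant under multiplication by $z^y$, for any integral class $y$ and any $|z|=1$. We apply subharmonicity in $z$ twice.

With $y=\psi$, it shows that replacing $J$ by $\lambda J$ does not increase $\mathfrak m(f_N)$. With $y$ the sum of the classes of the blocked surfaces, evaluation at $z=0$ shows that deleting the blocked arrows does not increase it either.

By (5), the remaining determinant is $\det(1-Q_\chi)$ times factors $1\pm\lambda^l\chi(g)$ from the isolated cycles. The logarithms of the moduli of these factors have mean zero.

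The determinant $\det(1-Q_\chi)$ is a product over the components of the preimage of $X$. Fix one component. By Proposition 7.1, the class of a wall over $Y_5^\alpha$ through one of its marked points restricts to the indicator of that single point. So translating $\chi$ inserts arbitrary phases at the marked points of this component. Integrating each factor separately gives
$$\mathfrak m(f_N)\ge\iint\log|\det(1-ZQ_\chi)|\,dZ\,d\chi,\tag{6}$$
where $Z$ ranges over all diagonal unitary matrices.

**Step 2: capacity.** For a complex $m\times m$ matrix $A$ and a real diagonal matrix $s$, put
$$\Phi_A(s)=\tfrac12\log\det(1+B^*B),\qquad B=e^sAe^{-s}.$$
By Cauchy–Binet, $e^{2\Phi_A(s)}$ is the sum of the squared moduli of all minors of $B$. So $\Phi_A$ is convex and nonnegative. We claim that
$$\int\log|\det(1-ZA)|\,dZ\ge\inf_s\Phi_A(s)-m.\tag{7}$$

The polynomial $\det(1-ZA)$ is affine in each variable, and its coefficients are the principal minors $\pm\det A_{II}$. By Jensen's formula, the left side of (7) is at least $\max_I\log|\det A_{II}|$.

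For $Y=\operatorname{diag}(y_i)$, the coefficient of $y_1\cdots y_m$ in $\det(Y+AYA^*)$ is $\sum_I|\det A_{II}|^2$. By (C), this sum is at least $e^{-m}\inf e^{2\Phi_A}$. It has $2^m$ terms, so (7) follows.

**Step 3: the limiting capacity.** For $s\in\mathbb R^\nu$, define $\Phi_Q(s)$ by the same formula, using $\Delta$. We claim that
$$\inf_s\Phi_Q(s)\ge wv_\lambda-O(1).\tag{8}$$

Write $s_{ij}$ for the value of $s$ at $z_{(i,j)}$. Let $s_*=\min_j\max_is_{ij}$, attained at $j_0$. For each $j$, choose a row $(i,j)$ with $s_{ij}\ge s_*$. Choose all the columns $(i,j_0)$, which satisfy $s_{ij_0}\le s_*$.

On this submatrix, the scaling multiplies rows and columns by numbers that are at least 1. So $\Phi_Q(s)$ is at least $\mathcal L$ of the unscaled submatrix. There are finitely many such choices of rows and columns. Lemma 6.2 and Proposition 5.2 now give (8).

**Step 4: a coercive estimate.** An *excursion* is a directed path $e$ in $X$ between consecutive marked points. Let $|e|$ be its length and $\omega_e>0$ the modulus of its weight. Then $\sum_e|e|\,\omega_e<\infty$. By uniqueness of directed paths, distinct excursions with the same ends have different group labels.

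Discard the excursions that lie on no directed cycle. This replaces a block triangular matrix by its diagonal part, so (6) is unchanged. The new matrix is a limit of scalings of the old one, so (8) remains true. We still call it $Q$.

For a lift $\tilde e$ of $e$ to $M_N$, put $ds(\tilde e)=s(\text{start})-s(\text{end})$. We claim that, for $N$ far enough along the sequence and for all $\chi$, $s$ and $e$,
$$\sum_{\tilde e\text{ over }e}|ds(\tilde e)|\le K|e|\,\bigl(\Phi_{Q_\chi}(s)+n\bigr).\tag{9}$$
Here $K$ may depend on $w$, but not on $N$, $\chi$, $s$ or $e$.

First fix $e$. Choose a finite set $\mathcal E\ni e$ of excursions such that those outside $\mathcal E$ have total weight less than $\omega_e/2$. Far enough along the sequence, we can colour the lifts of $e$ with boundedly many colours so that the following holds. No lift of a member of $\mathcal E\setminus\{e\}$ runs from the start of a lift of $e$ to the end of a lift of $e$ of the same colour.

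Take a set $\mathcal S$ of lifts of one colour. Consider the submatrix of $Q_\chi$ whose rows are their starts and whose columns are their ends. It is a diagonal matrix with entries of modulus $\omega_e$, plus a matrix of norm at most $\omega_e/2$. So its determinant has modulus at least $(\omega_e/2)^{|\mathcal S|}$. Hence
$$\Phi_{Q_\chi}(s)\ge\sum_{\tilde e\in\mathcal S}ds(\tilde e)-O_e(n).$$
Summing over the colours bounds $\sum ds(\tilde e)^+$ by $O_e(\Phi_{Q_\chi}(s)+n)$.

The excursion $e$ lies on a directed cycle of excursions, and the sum of $ds$ over all lifts of that cycle is zero. So the negative parts obey the same bound. This proves (9) for any fixed finite set of excursions.

For the general case, work in a strongly connected component of $X$. For each vertex $v$, fix shortest directed paths $p_v$ from the set of marked points to $v$, and $p'_v$ from $v$ to that set. Every excursion $e$ is a product of $O(|e|)$ excursions of the forms $p_u\cdot(u\to v)\cdot p'_v$ and $p_vp'_v$, or their inverses. These form a finite set, so (9) follows.

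**Step 5: lower semicontinuity.** Let $y$ be an element of the full group $C^*$-algebra of $G^{(w)}$. Every diagonal entry of $y$ in the induced representation tends to its canonical trace, uniformly in $\chi$ and in the entry. This is clear for finitely supported $y$, and follows in general by approximation.

In particular, $\Phi_{Q_\chi}(s)/n\to\Phi_Q(s)$ when $s$ is lifted from $\mathbb R^\nu$. By (9), $\Phi_Q$ is proper modulo the functions that are constant on components. It is invariant under adding such functions, so it has a minimizer $s_0$.

Put $B=e^{s_0}Q_\chi e^{-s_0}$. The derivative of $\Phi_{Q_\chi}$ at $s_0$ in a direction $u$ is
$$\operatorname{Re}\operatorname{tr}\bigl((1+B^*B)^{-1}B^*[u,B]\bigr)=\sum_{\tilde e}\kappa(\tilde e)\,du(\tilde e).$$
Here $\kappa(\tilde e)$ is the real part of the diagonal entry, at the start of $\tilde e$, of $B_e(1+B^*B)^{-1}B^*$, and $B_e$ is the term of $B$ belonging to $e$.

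The same formula for $Q$ defines numbers $\kappa_\infty(e)$. Since $s_0$ minimizes $\Phi_Q$, the flow $\kappa_\infty$ has zero divergence at every marked point. So does its lift to $M_N$. By the convergence of diagonal entries,
$$|\kappa(\tilde e)-\kappa_\infty(e)|\le\omega_e\,\delta_N(e),$$
where the $\delta_N(e)$ are uniformly bounded, independent of $\chi$, and tend to $0$ for each $e$.

Convexity, (9) and dominated convergence now give, uniformly in $s$ and $\chi$,
$$\begin{aligned}\Phi_{Q_\chi}(s)&\ge\Phi_{Q_\chi}(s_0)+\sum_{\tilde e}\bigl(\kappa(\tilde e)-\kappa_\infty(e)\bigr)\,d(s-s_0)(\tilde e)\\&\ge n\,\Phi_Q(s_0)-o(1)\bigl(\Phi_{Q_\chi}(s)+n\bigr).\end{aligned}$$
Thus $\inf_s\Phi_{Q_\chi}(s)\ge n\Phi_Q(s_0)-o(n)$. Combine this with (6), with (7) for $m=\nu n$, and with (8). ∎

We have $\operatorname{vol}M_N=n\,(w+[G:G_1])\operatorname{vol}M$. Choose $\lambda$ close to 1 using (2), then $w$ large, and then $N$ far along the sequence. This gives the following.

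**Theorem 8.2.** *For every $\varepsilon>0$, every finite-index subgroup of $\Gamma$ contains a finite-index subgroup $N\le G$, normal in $\Gamma$, such that*
$$\mathfrak m(f_N)\ge\Bigl(\frac1{6\pi}-\varepsilon\Bigr)\operatorname{vol}M_N.$$

## 9. From Mahler measure to torsion

Fix such an $N$, and put $L=H_1(N)/\mathrm{torsion}\cong\mathbb Z^b$. For an odd prime $p$, let
$$N(p)=\ker(N\to L/pL).$$
This subgroup is characteristic in $N$, so it is normal in $\Gamma$.

Put $O=\mathbb Z[1/p,\zeta]$, where $\zeta=e^{2\pi i/p}$. The ring $\mathbb Z[1/p][L/pL]$ is the product of $\mathbb Z[1/p]$ and one copy of $O$ for each Galois orbit of nontrivial characters $\chi$. So $H_1(N(p);\mathbb Z[1/p])$ contains the direct sum of the groups $H_1(M_N;O_\chi)$ over these orbits.

**Lemma 9.1.** *Let $E'\subset L\setminus\{0\}$ be finite. For infinitely many $p$ there is a Galois-stable set $\Xi$ of nontrivial characters of $L/pL$, each nontrivial on every element of $E'$, such that the groups $H_1(M_N;O_\chi)$, $\chi\in\Xi$, are finite and*
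$$\sum_{\chi\in\Xi/\mathrm{Gal}}\log|H_1(M_N;O_\chi)|\ge p^b\bigl(\mathfrak m(f_N)-o(1)\bigr).$$

*Proof.* Choose coordinates so that the exponent of $y_1$ is a positive multiple of $\psi$. Then $f=f_N$ is a polynomial in $y_1$ with constant term 1. Thus
$$f=\prod_j\bigl(1-r_j(y')y_1\bigr),\qquad y'=(y_2,\dots,y_b),$$
where the $r_j$ are bounded on the torus.

Take $p$ as in (D), and fix a tuple $y'$ of $p$-th roots of unity. For each $j$, set aside the two $p$-th roots of unity $y_1$ at which $|1-r_jy_1|$ is smallest. By monotonicity, the sum of $\log|f|$ over the remaining $y_1$ is at least $p\sum_j\log^+|r_j|-O(1)$. By (D), each nonzero value that was set aside contributes at least $-c\log p$.

The function $\sum_j\log^+|r_j(y')|$ is continuous, with integral $\mathfrak m(f)$. Therefore
$$\sum_{\chi^p=1,\ f(\chi)\ne0}\log|f(\chi)|\ge p^b\bigl(\mathfrak m(f)-o(1)\bigr).\tag{10}$$

Let $f_0$ be the lowest nonzero homogeneous part of the Taylor expansion of $f$ at $(1,\dots,1)$. Let $\Xi$ consist of the nontrivial characters $\chi=(\zeta^{a_1},\dots,\zeta^{a_b})$ such that $f_0(a)\not\equiv0\pmod p$ and $\chi$ is nontrivial on every element of $E'$ and of the set $E$ from Lemma 3.1.

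Only $O(p^{b-1})$ characters are excluded, and $\log|f|$ is bounded above. So (10) remains true for the sum over $\Xi$.

For $\chi\in\Xi$, the $(1-\zeta)$-adic valuation of $f(\chi)$ equals $\deg f_0$. In particular $f(\chi)\ne0$. By Lemma 3.1(b),
$$|H_1(M_N;O_\chi)|=|O/f(\chi)O|=p^{-\deg f_0}\,\bigl|\operatorname{Norm}f(\chi)\bigr|.$$
Summing logarithms over the Galois orbits proves the lemma. ∎

**Proof of Theorem 1.** We first show that, for any $\varepsilon>0$, any torsion-free finite-index $N_0\lhd\Gamma$ contains a finite-index $N'\lhd\Gamma$ with
$$\log t(N')\ge\Bigl(\frac1{6\pi}-\varepsilon\Bigr)\operatorname{vol}M_{N'}.\tag{11}$$
If $\Gamma$ is cocompact, take $N'=N(p)$, and apply Theorem 8.2 and Lemma 9.1.

Suppose $\Gamma$ has cusps. The cusp stabilizers preserve every slope, so we can choose a $\Gamma$-invariant system of arbitrarily long slopes on $M_{N_0}$. By Thurston's hyperbolic Dehn filling theorem, filling gives a closed hyperbolic manifold. Its volume is arbitrarily close to $\operatorname{vol}M_{N_0}$, and its core curves are geodesics.

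The filling kernel is normal in $\Gamma$. Let $\bar\Gamma$ be the quotient. It is a group of the kind treated in §§2–8.

Cyclic subgroups are virtual retracts, so in all sufficiently deep regular covers every lift of a core has infinite order in $H_1$. Choose such a subgroup $\bar N\lhd\bar\Gamma$ by Theorem 8.2. Apply Lemma 9.1, with $E'$ the set of classes of the lifted cores. Let $N$ and $N'$ be the preimages in $\Gamma$ of $\bar N$ and $\bar N(p)$.

The manifold $M_N$ is the complement of the cores in $M_{\bar N}$. For $\chi\in\Xi$, the filling solid tori and their boundaries are acyclic with coefficients $O_\chi$. Hence
$$H_1(M_N;O_\chi)\cong H_1(M_{\bar N};O_\chi).$$
The direct sum of these groups over $\Xi/\mathrm{Gal}$ embeds in $H_1(N';\mathbb Z[1/p])$. This proves (11).

Now apply (11) repeatedly, with $\varepsilon=1/k$. At stage $k$, work inside the previous subgroup and inside all subgroups of index at most $k$. The resulting normal chain has lower limit at least $1/6\pi$. Lê's upper bound [Lê2, Theorem 1] shows that the limit exists and equals $1/6\pi$. ∎

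**Proof of Theorem 2.** Apply Theorem 8.2 to $\Gamma=\pi_1M$, using the given fibration. Let the fiber $\Sigma'$ of $M_{N(p)}$ have genus $g'$ and degree $d$ over $\Sigma$. Its monodromy $\varphi'$ lifts some $\varphi^k$, and $M_{N(p)}$ has degree $kd$ over $M$.

By the filtration in Lemma 3.1, $\det(1-z^k\varphi'_*)$ equals $\prod_{\chi^p=1}f_N(\chi z^\psi)$ up to cyclotomic factors. By the continuity used in Lemma 9.1, its logarithmic Mahler measure is $p^b(\mathfrak m(f_N)+o(1))$.

Since $\varphi'_*$ is symplectic, this measure is at most $g'\log\rho(\varphi')$. So for large $p$,
$$g'\log\rho(\varphi')\ge\Bigl(\frac1{6\pi}-2\varepsilon\Bigr)kd\operatorname{vol}M.$$
Finally, $2g'-2=d\,|\chi(\Sigma)|$, and $d$ can be made arbitrarily large. ∎
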